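\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[pdfborder={0 0 0}]{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\ci}{\mathfrak c}
\newcommand{\D}{\mathsf D}
\newcommand{\C}{\mathcal C}
\newcommand{\Q}{\mathcal Q}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newenvironment{announced}[1]
 {\par\medskip\noindent\textbf{Theorem~\ref{#1}.}\ \itshape}{\par\medskip}

\title{A short proof that Cohen--Macaulay ideals in polynomial rings are glicci}
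\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Somasundaram recently proved the glicci conjecture for ideals of dimension at
most two and for monomial ideals. We give one short proof of these results,
and it needs neither restriction: over an infinite field, every homogeneous
Cohen--Macaulay ideal in a polynomial ring, and every Cohen--Macaulay ideal in
a power series ring, is in the Gorenstein linkage class of a complete
intersection. We also recover his theorems on $\m$-primary ideals in
Gorenstein rings and on doubly layered modules in dimension two.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The algebraic theory of linkage begins with Peskine and Szpiro \cite{PS}, and
its Gorenstein form with Schenzel \cite{Sch}. Two proper ideals $I,J$ of a
Gorenstein local ring $R$ are \emph{Gorenstein linked}, written $I\sim_G J$,
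if $H:I=J$ and $H:J=I$ for some ideal $H$ with $R/H$ Gorenstein. When $H$ is
generated by a regular sequence we write $I\sim J$. An ideal is \emph{glicci}
if a finite chain of Gorenstein links joins it to a complete intersection, and
\emph{licci} if links of the second kind suffice. Over a graded ring we
require all the ideals involved to be homogeneous. Links preserve the
Cohen--Macaulay property, and the converse problem was raised in
\cite[Question~1.6]{KMMNP}.

\begin{conjecture}[glicci conjecture]\label{conj}
Every homogeneous Cohen--Macaulay ideal of positive height in a standard
graded polynomial ring is glicci.
\end{conjecture}

The case of height two is classical. Other known cases include Gorenstein
ideals \cite{CDH}, determinantal ideals \cite{KMMNP,Gor}, Artinian monomial
ideals \cite{HU}, and ideals of weakly vertex decomposable complexes
\cite{NR}; see \cite{CD} for recent work in the last direction. The closest
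earlier work is that of Somasundaram \cite{Som}. He proves the conjecture for
ideals of dimension zero, one and two, and for monomial ideals, by a separate
argument in each case. In Section~\ref{sec:poly} we treat all ideals at once.

\begin{announced}{main}
Let $k$ be an infinite field, let $S$ be $k[x_1,\dots,x_n]$ with its standard
grading or $k[[x_1,\dots,x_n]]$, and let $I$ be a (homogeneous)
Cohen--Macaulay ideal of height $g\ge2$. Then $I$ contains an ideal $K$,
generated by a (homogeneous) regular sequence of length $g-2$, such that $I/K$
is glicci in $S/K$. In particular, $I$ is glicci.
\end{announced}

Cohen--Macaulay ideals of height one in $S$ are principal, so this proves
Conjecture~\ref{conj} over infinite fields. It contains
\cite[Theorem~9.1]{Som}, on dimensions one and two, and
\cite[Theorem~10.7]{Som}, on monomial ideals.

Two of the principal results of \cite{Som} allow a singular ambient ring. They
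are Theorem~7.5 there and the theorem on $\m$-primary ideals stated in its
introduction. We prove both in Section~\ref{sec:two}, with the same
hypotheses; the conventions on rings are given below.

\begin{announced}{primary}
Let $R$ be a Gorenstein ring of dimension $d\ge2$ with infinite residue field,
either local or standard graded over an Artinian local ring. Let $I$ be
$\m$-primary. Then $I/K$ is glicci in $R/K$ for every Gorenstein ideal
$K\subseteq I$ of height at most $d-2$.
\end{announced}

\begin{announced}{layered}
Over a two-dimensional Gorenstein ring, local or graded, every orientable
maximal Cohen--Macaulay module is stably isomorphic to a doubly layered module
with all layers of type (i), and to one with all layers of type (ii).
\end{announced}

The proof of Theorem~\ref{main} has three parts. Write $A=S/K$, and let
$\D(A)$ be its singularity category.
\begin{enumerate}
\item If $S/I$ is an iterated extension in $\D(A)$ of Gorenstein quotients of
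codimension two, then $I/K$ is glicci. Each factor is removed by two links
(Proposition~\ref{twolinks}).
\item The module $S/I$ is obtained from complete intersections of height $g$
by taking kernels, cokernels and extensions (Proposition~\ref{devissage}).
\item For a suitable $K$, extensions alone suffice in $\D(A)$
(Lemma~\ref{shifts}).
\end{enumerate}
In (1) we follow the canonical module and write the linking ideal down
directly. This removes the need for Rao's theorem and for the criterion by
doubly layered modules, which occupy Sections~5 and~6 of \cite{Som}. Part (2)
replaces the arguments particular to dimensions one and two, as well as the
coresolution of a monomial ideal. Part (3) replaces the inductive construction
of \cite[Section~10.2]{Som} by one explicit chain of ideals.

\subsection{Notation and conventions}
\begin{itemize}
\item[(i)] The letter $A$ denotes a Gorenstein ring of dimension at least two.
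Either $A$ is local, or $A=\bigoplus_{n\ge0}A_n$ is graded with $A_0$ local and
$\hgt(A_nA)\ge2$ for $n\gg0$. Its (homogeneous) maximal ideal is $\m$, and
$k=A/\m$ is infinite.
\item[(ii)] We call $A$ \emph{standard} if it is local, or if $A=A_0[A_1]$
with $A_0$ Artinian. In the latter case the height condition in (i) is
automatic.
\item[(iii)] Modules are finitely generated. Over a graded ring, modules,
ideals and elements are homogeneous, maps have degree zero, and $M(j)$ is a
twist of $M$. Over an ungraded ring, degrees and twists are to be ignored, so
that $A_0=A$ and $M_d=M$.
\item[(iv)] An ideal is Cohen--Macaulay or Gorenstein if its quotient ring is.
For a Cohen--Macaulay ideal $L\subset A$ of height two,
$\omega_L=\Ext^2_A(A/L,A)$.
\item[(v)] MCM stands for maximal Cohen--Macaulay. We write $M^*$ for the dual
of $M$, $\Omega M$ for its first syzygy, and $\mu(M)$ for its minimal number
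of generators. ``In codimension one'' means at every prime of height at most
one.
\end{itemize}

\subsection{Sources}
The method of cutting down to height two and removing rank-two MCM modules by
Gorenstein links is due to Casanellas, Drozd and Hartshorne.
Proposition~\ref{twolinks} is a version of \cite[Proposition~3.4]{CDH} with a
shorter proof. Three further ideas are Somasundaram's: using a composition
series in dimension two, as in Section~\ref{sec:two}; the projection argument
of Lemma~\ref{projection}, including the element $z\pi+w$
\cite[Lemmas~9.7 and~9.12]{Som}; and controlling syzygies by choosing $K$
along flags of complete intersections \cite[Theorem~10.12]{Som}. What we add is
that the projection can be iterated in every dimension, and that the flags work
for arbitrary complete intersections, for the elementary reason given in
Lemma~\ref{shifts}. Arguments related to Proposition~\ref{devissage} are
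familiar in $K$-theory \cite{CF,Qui}.

No result of \cite{Som} is used below. We do not treat its other topics, such
as Golod ideals, deviation, and linkage for nonstandard gradings.

\section{Preliminaries}

Everything in this section is standard.

\subsection{Basic elements}
An element of $M$ is \emph{basic} if its image in $M\otimes\kappa(\p)$ is
nonzero whenever $\hgt\p\le1$. Such a prime $\p$ does not contain $A_n$ for
$n\gg0$. Hence $M_d$ generates $M$ in codimension one for $d\gg0$. The next
lemma is a form of the theorem of Eisenbud and Evans \cite{EE}, proved as in
Bruns \cite{Bru}; compare \cite[Lemma~6.1]{Som}.

\begin{lem}\label{basic}
Let $M$ be free of rank $r\ge2$ in codimension one. Let $u\in M_d$, and let
$V\subseteq M_d$ be an $A_0$-submodule that generates $M$ in codimension one.
Then $u+V$ contains a basic element.
\end{lem}

\begin{proof}
We consider only primes of height at most one. Let $\Lambda\subseteq A_0$ be a
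set of representatives for $k$; its elements remain distinct in every
$\kappa(\p)$. If $v_1,\dots,v_s$ generate $V$, then $u'+\sum_i t^iv_i$ lies in
a given proper subspace of $M\otimes\kappa(\p)$ for at most $s$ values
$t\in\Lambda$. So each coset $u'+V$ has an element avoiding prescribed proper
subspaces at finitely many primes.

Choose $x\in u+V$ nonzero at the minimal primes. The primes where $x$ vanishes
lie in a closed set containing no minimal prime, so there are finitely many.
Choose $y\in V$ outside the span of $x$ at these primes and at the minimal
primes. For the same reason, $x$ and $y$ are dependent at only finitely many
primes, and they never vanish together. Each of these primes excludes at most
one $t\in\Lambda$, and $x+ty$ is basic for all other $t$.
\end{proof}

\subsection{Orientable modules}
A module $M$ is \emph{orientable} of rank $r$ if it is free of rank $r$ in
codimension one and $(\bigwedge^rM)^{**}$ is free; see \cite[Section~1]{HK}.
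Duals of orientable modules are orientable, and so are ideals of height at
least two. In a short exact sequence of modules that are free of constant rank
in codimension one, two orientable terms force the third to be orientable. A
reflexive orientable module of rank one is free, by the definition. The next
lemma is the Serre correspondence; compare \cite[Proposition~2.9]{CDH}.

\begin{lem}\label{serre}
A proper ideal $G\subset A$ of height at least two is Gorenstein of height two
if and only if there is an exact sequence $0\to A(i)\to E\to G\to0$ with $E$
MCM. Such an $E$ is orientable of rank two.
\end{lem}

\begin{proof}
Any extension of this shape gives an exact sequence
\[
A(-i)\longrightarrow\Ext^2_A(A/G,A)\longrightarrow\Ext^1_A(E,A)\longrightarrow0
\]
and isomorphisms $\Ext^{s+1}_A(A/G,A)\cong\Ext^s_A(E,A)$ for $s\ge2$. If $E$ is
MCM, then $\Ext^s_A(A/G,A)$ is zero for $s\ne2$ and cyclic for $s=2$, so $G$ is
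Gorenstein of height two. Conversely, for such a $G$, take the extension given
by a generator of $\Ext^1_A(G,A)\cong\omega_G$. Then $\Ext^s_A(E,A)=0$ for all
$s>0$.
\end{proof}

\subsection{Linkage}\label{sub:link}
Let $H\subsetneq I$ be ideals of height two in $A$, with $H$ Gorenstein and $I$
Cohen--Macaulay, and set $L=H:I$. By \cite{PS,Sch}, the ideal $L$ is
Cohen--Macaulay of height two, and
\begin{equation}\label{eq:link}
H:L=I,\qquad \omega_L\cong(I/H)(j)\quad\text{for some }j.
\end{equation}
If $H$ is generated by a regular sequence of degrees $a,b$, then $j=a+b$.

Links lift modulo a regular sequence. Indeed, taking inverse images preserves
colon ideals, Gorenstein ideals and complete intersections. So if $K\subseteq
I$ is generated by a regular sequence and $I/K$ is glicci, then $I$ is glicci.

\begin{thm}[Ap\'ery, Gaeta; {\cite[Theorem~3.2]{PS}}]\label{gaeta}
If $A$ is standard, every perfect ideal $J\subset A$ of height two is licci.
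\end{thm}

We recall the argument, to make clear that the links are homogeneous. There is
a regular sequence $\alpha,\beta$ that is part of a minimal generating set of
$J$. In the graded case, take general elements in the first degrees $d$ for
which $J_{\le d}A$ has height at least one and at least two. If $\mu(J)\ge3$,
the mapping cone shows that $(\alpha,\beta):J$ is perfect with fewer
generators.

\subsection{The singularity category}
Let $\D(A)$ be the bounded derived category of $A$-modules modulo perfect
complexes, with suspension $[1]$. Buchweitz \cite[Theorem~4.4.1]{Buc} shows
that it is equivalent to the stable category of MCM modules; the proof is the
same for graded modules. We use the following facts.
\begin{itemize}
\item[(D1)] Short exact sequences of modules give triangles. A module is zero
in $\D(A)$ if and only if it has finite projective dimension. Thus $A/I\cong
I[1]$ for every ideal $I$.
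\item[(D2)] If $E$ is MCM and $X$ is any module, each morphism $E\to X$ in
$\D(A)$ is represented by a homomorphism. (Apply the equivalence to an MCM
approximation of $X$.)
\item[(D3)] MCM modules $X,Y$ are isomorphic in $\D(A)$ if and only if they are
\emph{stably isomorphic}, that is, isomorphic after adding free summands.
Moreover, $\Hom_{\D(A)}(Y,X[1])=\Ext^1_A(Y,X)_0$.
\end{itemize}
Fact (D3) is needed only for Theorem~\ref{layered}.

For a class $\mathcal X$ of objects, let $\langle\mathcal X\rangle$ be the
smallest class that contains $0$ and all twists of members of $\mathcal X$, and
is closed under isomorphisms and extensions. We do not close it under
suspension. By the octahedral axiom, $X\in\langle\mathcal X\rangle$ if and only
if there are triangles
\begin{equation}\label{eq:tower}
E_i\longrightarrow X_i\longrightarrow X_{i+1}\longrightarrow E_i[1]
\qquad(0\le i<r)
\end{equation}
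with $X_0=X$, $X_r=0$, and each $E_i$ a twist of a member of $\mathcal X$.

\section{Linkage and extensions of Gorenstein quotients}

In this section $A$ is standard. Let $\mathcal G$ be the class of modules
$A/G$, where $G$ is a Gorenstein ideal of height two.

\begin{thm}\label{criterion}
Let $I\subset A$ be a Cohen--Macaulay ideal of height two. If
$A/I\in\langle\mathcal G\rangle$ in $\D(A)$, then $I$ is glicci.
\end{thm}

All Gorenstein links in this paper that are not complete intersection links
come from the following proposition.

\begin{prop}\label{twolinks}
Let $L\subset A$ be a Cohen--Macaulay ideal of height two, let $E$ be an
orientable MCM module of rank two, and let
$E\xrightarrow{\psi}\omega_L\to Y\to E[1]$ be a triangle in $\D(A)$. Then there
are links $L\sim J\sim_G L'$ such that $\omega_{L'}$ is isomorphic in $\D(A)$
to a twist of $Y$.
\end{prop}

\begin{proof}
\textbf{1. The first link.}
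Choose a regular sequence $\alpha,\beta\in\m L$ whose degrees $a,b$ are so
large that $(E^*)_a$ and $(E^*)_b$ each generate $E^*$ in codimension one. Put
$\ci=(\alpha,\beta)$ and $J=\ci:L$. By \eqref{eq:link} we have
$\mu(\omega_J)=\mu(L/\ci)=\mu(L)\ge2$, so $J$ is not Gorenstein. Since
$\ci=0$ in $\D(A)$, we also have
\[
\omega_L\cong(J/\ci)(a+b)\cong J(a+b)\qquad\text{in }\D(A).
\]
By (D2), $\psi$ is represented by a homomorphism $\varphi\colon E\to J(a+b)$.
We view $\varphi$ as an element of $(E^*)_{a+b}$.

\smallskip\noindent\textbf{2. The linking ideal.}
Let $V=\alpha(E^*)_b+\beta(E^*)_a$. The maps in $V$ have image in $\ci$, so
adding one of them to $\varphi$ does not change $\psi$. No prime of height at
most one contains both $\alpha$ and $\beta$, so $V$ generates $E^*$ in
codimension one. By Lemma~\ref{basic} we may therefore assume that $\varphi$ is
basic. This says that the ideal $H=\varphi(E)\subseteq J$ has height at least
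two. The kernel of $\varphi$ is reflexive and orientable of rank one, hence
free. By Lemma~\ref{serre}, $H$ is Gorenstein of height two. In particular
$H\ne J$.

\smallskip\noindent\textbf{3. The second link.}
Put $L'=H:J$. The map $E\to H(a+b)$ has free kernel, so it is an isomorphism in
$\D(A)$. It identifies $\psi$ with the inclusion $H(a+b)\to J(a+b)$. Hence
$Y\cong(J/H)(a+b)$, which is a twist of $\omega_{L'}$ by \eqref{eq:link}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{criterion}]
Let $\mathcal E$ be the class of orientable MCM modules of rank two. By
Lemma~\ref{serre}, each member of $\mathcal G$ is isomorphic to $E[1]$ for some
$E\in\mathcal E$. Since $A/I\cong I[1]$, we get $I\in\langle\mathcal E\rangle$.
Link $I$ to an ideal $L$ by a complete intersection $\ci\subsetneq I$. Then
$\omega_L$ is a twist of $I/\ci$, so $\omega_L\in\langle\mathcal E\rangle$.

Choose triangles \eqref{eq:tower} for $\omega_L$, and apply
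Proposition~\ref{twolinks} to each in turn, twisting as needed. We reach an
ideal $L'$ with $\omega_{L'}=0$ in $\D(A)$. Thus $\omega_{L'}$ is perfect of
grade two, and so is its dual $\Ext^2_A(\omega_{L'},A)\cong A/L'$. By
Theorem~\ref{gaeta}, $L'$ is licci.
\end{proof}

\section{Zero-dimensional ideals and doubly layered modules}\label{sec:two}

If $\dim A=2$, then $\m$ is a Gorenstein ideal of height two, and every module
of finite length lies in $\langle k\rangle$. Both results of this section
follow from this observation. Neither is needed in Section~\ref{sec:poly}.

\begin{thm}\label{primary}
Let $R$ be a Gorenstein ring of dimension $d\ge2$ with infinite residue field,
either local or standard graded over an Artinian local ring. Let $I$ be
$\m$-primary. Then $I/K$ is glicci in $R/K$ for every Gorenstein ideal
$K\subseteq I$ of height at most $d-2$. In particular, $I$ is glicci.
\end{thm}

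\begin{proof}
Divide $R/K$ by a regular sequence in $I/K$ to obtain a standard ring $A$ of
dimension two. Then $A/IA\in\langle k\rangle\subseteq\langle\mathcal G\rangle$.
Apply Theorem~\ref{criterion} and lift the links to $R/K$.
\end{proof}

A module has \emph{type (i)} if it is a nonfree orientable MCM module of rank
two, and \emph{type (ii)} if it is $(\Omega E)^*$ with $E$ of type (i). A
module is \emph{doubly layered} if it has a finite filtration, possibly empty,
with factors of type (i) followed by factors of type (ii)
\cite[Definition~4.4]{CDH}. In the next theorem $A$ need not be standard.

\begin{thm}\label{layered}
Suppose $\dim A=2$, and let $N$ be an orientable MCM module. Then $N$ is stably
isomorphic to a module filtered by modules of type (i), and also to a module
filtered by modules of type (ii).
\end{thm}

\begin{proof}
We may assume that $N$ is not free, so that $A$ is not regular. Let $E$ be the
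module that Lemma~\ref{serre} attaches to $\m$. Then $k\cong E[1]$ in $\D(A)$,
so $E$ is nonfree and has type (i).

Let $r$ be the rank of $N$. Applying Lemma~\ref{basic} $r-1$ times gives a free
submodule $F\subset N$ such that $C=N/F$ is orientable of rank one. By the
depth lemma $C$ has positive depth. Hence the map $C\to C^{**}\cong A(j)$,
which is bijective in codimension one, is injective with cokernel $W$ of finite
length. So $N[1]\cong C[1]\cong W\in\langle k\rangle$, that is,
$N\in\langle E\rangle$.

The same argument applies to $\Omega N\cong N[-1]$ and gives
$N\in\langle E[1]\rangle$. Dualizing a free cover of $E^*$ shows that
$E[1]\cong(\Omega(E^*))^*$, which has type (ii).

Finally, by (D3) and induction on the number of triangles in \eqref{eq:tower},
an MCM module in $\langle X\rangle$, with $X$ MCM, is stably isomorphic to a
module filtered by twists of $X$. Take $X=E$ and $X=(\Omega(E^*))^*$.
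\end{proof}

\section{Cohen--Macaulay ideals in polynomial and power series rings}
\label{sec:poly}

In this section $k$ is an infinite field, and $S$ is either
$k[x_1,\dots,x_n]$ with its standard grading or $k[[x_1,\dots,x_n]]$.

\begin{thm}\label{main}
Let $I\subset S$ be a Cohen--Macaulay ideal of height $g\ge2$. There is a
regular sequence $f_1,\dots,f_{g-2}\in I$ such that, with
$K=(f_1,\dots,f_{g-2})$, the ideal $I/K$ is glicci in $S/K$. In particular, $I$
is glicci.
\end{thm}

We prepare the proof in two independent subsections.

\subsection{Building modules from complete intersections}

\begin{defi}
For a Noetherian ring $B$ and $g\ge1$, let $\C_g(B)$ be the smallest class of
$B$-modules with these properties. It contains $0$ and all twists of
$B/(y_1,\dots,y_g)$, for regular sequences $y_1,\dots,y_g$. If it contains two
terms of a short exact sequence, it contains the third.
\end{defi}

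The quotient by a regular sequence of length greater than $g$ also lies in
$\C_g(B)$, as one sees by adding one element at a time. A flat map $B\to B'$
carries $\C_g(B)$ into $\C_g(B')$, since the image of a regular sequence is
regular or generates the unit ideal.

\begin{prop}\label{devissage}
Every $S$-module whose annihilator has height at least $g$ lies in $\C_g(S)$.
\end{prop}

Let $R\subset S$ be the polynomial or power series ring in the first $n-1$
variables, and put $v=x_n$. For a prime $\p$ of $R$, the subscript $\p$ denotes
localization at $R\setminus\p$.

\begin{lem}\label{projection}
Let $P$ be a prime of $R[v]$, and put $\q=P\cap R$ and $e=\hgt\q$. If
$P\ne\q R[v]$, there is an ideal $H\subseteq P$, generated by a regular
sequence of length $e+1$, such that $H_\p=P_\p$ for every prime $\p$ of $R$ of
height at most $e$.
\end{lem}

\begin{proof}
Choose $\pi\in P$ whose image in $(R/\q)[v]$ is nonzero of least degree in $v$.
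In the graded case $\pi$ can be taken homogeneous, by passing to a component.
Division in $\kappa(\q)[v]$ gives $P_\q=(\q,\pi)_\q$.

Since $R_\q$ is regular, there is a regular sequence $a_1,\dots,a_e\in\q$ that
generates $\q R_\q$. If $\q$ is maximal, take the variables. Otherwise take
general forms of large degree in $\q$, or, in the local case, general linear
combinations of its generators. Let $\q,\q_1,\dots,\q_s$ be the associated
primes of $\mathfrak a=(a_1,\dots,a_e)$; all have height $e$. Choose
\[
z\in\bigcap_i\q_i\setminus\q,\qquad w\in\q\setminus\bigcup_i\q_i,
\]
with $z=1$ and $w=0$ if $s=0$. In the graded case with $s>0$, multiply $z$ or
$w$ by a power of a linear form of $R$ outside these primes, so that $z\pi+w$
is homogeneous. Set
\[
H=(a_1,\dots,a_e,\;z\pi+w)\subseteq P.
\]
The last generator is congruent to $z\pi\ne0$ modulo $\q R[v]$ and to $w\ne0$
modulo $\q_iR[v]$. So the generators form a regular sequence.

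Let $\hgt\p\le e$. If $\mathfrak a\not\subseteq\p$, then $H_\p$ is the unit
ideal. The same holds if $\p=\q_i$, because $w$ is a unit and $z$ is nilpotent
in $R_\p/\mathfrak a_\p$. In both cases $H_\p=P_\p$. The only remaining case is
$\p=\q$, where $H_\q=(\q,\pi)_\q=P_\q$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{devissage}]
We use induction on $n$, the case $n=0$ being trivial. By prime filtrations, it
suffices to treat quotients by primes of height at least $g$.

\smallskip\noindent\textbf{1. Primes of $R[v]$.}
We show that $R[v]/P\in\C_g(R[v])$ for every prime $P$ of height at least $g$,
by descending induction on the height $e$ of $\q=P\cap R$.

If $P=\q R[v]$, then $e\ge g$. So $R/\q\in\C_g(R)$ by induction on $n$, and
flat base change gives the claim. Otherwise $e+1=\hgt P\ge g$. Take $H$ from
Lemma~\ref{projection}; then $R[v]/H\in\C_g(R[v])$. Every prime in the support
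of $P/H$ contracts to a prime of height greater than $e$, and hence has height
at least $g$. A prime filtration and the induction on $e$ give
$P/H\in\C_g(R[v])$. The claim now follows from
\[
0\longrightarrow P/H\longrightarrow R[v]/H\longrightarrow R[v]/P
\longrightarrow0.
\]
This completes the polynomial case, where $S=R[v]$.

\smallskip\noindent\textbf{2. Primes of $R[[v]]$.}
Let $P\subset S=R[[v]]$ be a prime of height at least $g$. By Weierstrass
preparation, after a change of coordinates $P$ contains a distinguished
polynomial $h\in R[v]$. Then $S/hS=R[v]/(h)$, so $P=P_0S$ with
$P_0=P\cap R[v]$. Since $R[v]\to S$ is flat, $\hgt P_0=\hgt P$. Apply Step~1 to
$P_0$ and extend scalars to $S$.
\end{proof}

\subsection{Syzygies of adapted complete intersections}
Fix a regular sequence $f_1,\dots,f_g$ in $S$, with $g\ge2$, and put
\[
A=S/(f_1,\dots,f_{g-2}),\qquad T=S/(f_1,\dots,f_g).
\]
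Then $A$ is standard, and $T=0$ in $\D(A)$. Call a sequence of nonunits
$y_1,\dots,y_g$ \emph{adapted} if
\[
f_j\in(y_1,\dots,y_j)\qquad\text{for }1\le j\le g.
\]
The ideal $Q=(y_1,\dots,y_g)$ then contains $f_1,\dots,f_g$, so it is a
complete intersection of height $g$. Let $\Q$ be the class of these quotients
$S/Q$. Viewed as $A$-modules, they belong to $\mathcal G$.

\begin{lem}\label{shifts}
The class $\langle\Q\rangle$ is a triangulated subcategory of $\D(A)$.
\end{lem}

\begin{proof}
The class is closed under extensions, so it is enough to show that it contains
$(S/Q)[-1]$ and $(S/Q)[1]$ for each adapted sequence $y_1,\dots,y_g$. Consider
the chain
\[
(f_1,\dots,f_g)=Q_0\subseteq Q_1\subseteq\dots\subseteq Q_g=Q,\qquad
Q_j=(y_1,\dots,y_j,f_{j+1},\dots,f_g).
\]
Each $Q_j$ has height $g$, so its generators form a regular sequence. Fix
$j\ge1$. Write $f_j\equiv by_j$ modulo $(y_1,\dots,y_{j-1})$, and put
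$B=S/(y_1,\dots,y_{j-1},f_{j+1},\dots,f_g)$. Then $by_j$ is a nonzerodivisor on
$B$, so
\[
Q_j/Q_{j-1}=y_jB/by_jB\cong(B/bB)(-\deg y_j).
\]
If $b$ is a unit, this is zero. Otherwise the sequence
$y_1,\dots,y_{j-1},b,f_{j+1},\dots,f_g$ is again adapted, so $B/bB\in\Q$. Thus
$Q/Q_0$ is filtered by twists of members of $\Q$. The exact sequence
\[
0\longrightarrow Q/Q_0\longrightarrow T\longrightarrow S/Q\longrightarrow0
\]
now gives $(S/Q)[-1]\cong Q/Q_0\in\langle\Q\rangle$.

The functor $\Hom_T(-,T)$ is exact on MCM $T$-modules, and it takes each member
of $\Q$ to a twist of itself. Applying it to the same sequence embeds a twist
of $S/Q$ in $T$, with cokernel filtered by twists of members of $\Q$. Hence
$(S/Q)[1]\in\langle\Q\rangle$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
By Proposition~\ref{devissage}, there is a finite list of modules
$M_1,\dots,M_t=S/I$ in which each $M_i$ is one of the following: zero; a twist
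of the quotient by a regular sequence of length $g$; or a term of a short exact
sequence whose other two terms occur earlier. Let
$y^\lambda_1,\dots,y^\lambda_g$ be the finitely many regular sequences that
occur. By induction along the list, each $\Ann M_i$ has height at least $g$.
So, for $1\le j\le g$, the ideal
\[
\mathfrak b_j=\bigcap_i\Ann M_i\;\cap\;
\bigcap_\lambda(y^\lambda_1,\dots,y^\lambda_j)\subseteq I
\]
has height at least $j$. By prime avoidance there is a regular sequence
$f_1,\dots,f_g$ with $f_j\in\mathfrak b_j$.

Put $K=(f_1,\dots,f_{g-2})$ and $A=S/K$. Every $M_i$ is an $A$-module, and
every sequence $y^\lambda$ is adapted. By Lemma~\ref{shifts} and induction
along the list, every $M_i$ lies in
$\langle\Q\rangle\subseteq\langle\mathcal G\rangle$. In particular $S/I$ does.
Theorem~\ref{criterion} shows that $I/K$ is glicci in $A$, and the links lift
to $S$ as in Section~\ref{sub:link}. \qed

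\section{Further questions}

The proof of Theorem~\ref{main} uses the special form of $S$ only in
Proposition~\ref{devissage}. A positive answer to the first question would
therefore show that Cohen--Macaulay ideals are glicci in every regular local
ring with infinite residue field.

\begin{question}
Does Proposition~\ref{devissage} hold over every regular local ring?
\end{question}

Our ring $A$ depends on $I$ and is usually far from normal, and our links need
not be geometric.

\begin{question}
If $I\subset S$ is a radical Cohen--Macaulay ideal, can it be joined to a
complete intersection by Gorenstein links in which the two linked ideals never
share an associated prime?
\end{question}

\end{document}
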